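# A note on the rate of convergence of the gap distribution of Wigner matrices in the bulk

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhang conjectured that a single bulk eigenvalue gap of a generalized Wigner matrix of order $n$ is within Kolmogorov distance $n^{-1+\varepsilon}$ of its Gaussian counterpart, even if the entries take only two values. We prove this strong form of the conjecture in both symmetry classes. For constant off-diagonal variances we go further: adjusting the scale of the gap, as Bornemann did at the hard edge of the LUE, lowers the error to $n^{-3/2+\varepsilon}$. Undoing the adjustment gives an explicit $n^{-1}$ correction term, so the conjectured exponent is optimal. We connect this term with the fourth moment shift of Tao and Vu.

## 1. Introduction

Let $\mathcal S_n$ be the space of real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrices of order $n$, and put $\theta=2/\beta$. We write $H=(h_{ab})=\sum_\alpha x_\alpha E_\alpha$ in the orthonormal basis formed by $e_ae_a^*$, $(e_ae_b^*+e_be_a^*)/\sqrt2$ and, if $\beta=2$, $i(e_ae_b^*-e_be_a^*)/\sqrt2$, where $a<b$.

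Recall that $H$ is a *generalized Wigner matrix* if the $x_\alpha$ are independent and centered, if
$$
c_0\le n\,\mathbb E x_\alpha^2\le c_0^{-1},\qquad \mathbb P(\sqrt n\,|x_\alpha|>t)\le c_0^{-1}e^{-t^{c_0}}
$$
for a fixed $c_0>0$, and if $\sum_b\mathbb E|h_{ab}|^2$ has the same value $1+O(n^{-1})$ in all rows. (A scalar factor restores the customary value $1$.) The GOE or GUE, denoted by $G$, has $x_\alpha\sim N(0,\theta/n)$.

Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $H$, let $\rho$ be the semicircle density on $[-2,2]$, and let $\gamma_k$ be its $k/n$-quantile. For a bulk index, $\omega n\le k\le(1-\omega)n$ with $\omega>0$ fixed, gap universality ([14]; [6]) says that
$$
F_n^H(s)=\mathbb P\bigl(n\rho(\gamma_k)(\lambda_{k+1}-\lambda_k)\le s\bigr)\to F_\infty(s), \tag{1}
$$
where $F_\infty$ is the Gaudin–Mehta distribution.

Zhang [17] proved the first explicit rate, $\sup_s|F_n^H-F_n^G|\le n^{-1/2+\varepsilon}$, for entries supported on sufficiently many points, depending on $\varepsilon$. In Section 1.3 of that paper he *conjectured* that, for every $\varepsilon>0$ and uniformly in $k$,
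$$
\sup_s\bigl|F_n^H(s)-F_n^G(s)\bigr|=O(n^{-1+\varepsilon}). \tag{2}
$$
The strong form of his conjecture asks for this with just two points of support. Our first result is that *(2) holds for all generalized Wigner matrices.*

Our second result concerns generalized Wigner matrices with
$$
\mathbb E x_\alpha^2=\theta/n\ \text{ off the diagonal},\qquad \mathbb E x_\alpha^2=(\theta+\tau)/n\ \text{ on the diagonal}. \tag{3}
$$
Let $\kappa$ be the average of $n^2\,\mathbb E|h_{ab}|^4-1-\theta$ over $a<b$, and put
$$
p(x)=\frac\kappa4(x^3-2x)+\frac\tau2x,\qquad c_k=p'(\gamma_k).
$$
*Under (3), uniformly in $s$ and $k$,*
$$
F_n^H\Bigl(\Bigl(1+\frac{c_k}{n}\Bigr)s\Bigr)=F_n^G(s)+O(n^{-3/2+\varepsilon}), \tag{4}
$$
*and therefore*
$$
F_n^H(s)=F_n^G(s)-\frac{c_k}{n}\,sF_\infty'(s)+o(n^{-1}). \tag{5}
$$
Thus the distance in (2) is of exact order $n^{-1}$ whenever $c_k$ stays away from zero. For symmetric matrices of random signs, $c_k=(1-3\gamma_k^2)/2$.

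*Remark.* The plan comes from Bornemann [1], who cancels the leading error of the Laguerre kernel by tuning the scale, lifts the result to the distribution function, and recovers the correction term by Taylor's formula. Here there is no determinant to do the lifting, and $F_n^H$ may be a step function. Section 2 provides a substitute. At the hard edge, a fourth moment correction of the shape (5) was found for Gaussian divisible matrices by Edelman, Guionnet and Péché [5].

## 2. A reduction to smooth observables

Fix a small $\delta>0$ and put $L=n^\delta$, $m=\lceil10/\delta\rceil$. A quantity is *negligible* if it is $O(n^{-K})$ for every $K$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. Implied constants may depend on $\delta$, but never on $n,k,s$. We write $X\preceq Y$ if $X=O(L^CY)$ with an exponent $C$ that does not depend on $\delta$. It suffices to prove (2) and (4) with errors $\preceq n^{-1}$ and $\preceq n^{-3/2}$.

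Let $u_j$ be orthonormal eigenvectors, $y_j=n(\lambda_j-\gamma_k)$ and $d_j=y_{j+1}-y_j$. We call $H$ *good* if

- $\|H\|\le3$, $\sqrt n|x_\alpha|\le L$ and $n|u_j(a)|^2\le L$ for all $\alpha,j,a$;
- $|y_j|\le L$ for $|j-k|\le\log n$;
- no unit interval contains more than $\sqrt L$ of the $y_j$.

By the rigidity and delocalization estimates of [7], generalized Wigner matrices are good w.o.p.

The ordered eigenvalues of $G$ have a log-concave density. By Prékopa's theorem, so has the gap. Log-concave densities that converge weakly to a continuous density converge uniformly, even with a small exponential weight ([3], Proposition 2). Hence (1) gives, uniformly in $k$,
$$
\sup_s\,(1+|s|)\,\bigl|(F_n^G)'(s)-F_\infty'(s)\bigr|\to0. \tag{6}
$$
In particular, $F_n^G$ is uniformly Lipschitz.

### 2.1. Clusters

Take a smooth $\psi$ with values in $[0,1]$ that equals $1$ on $[0,1/2]$ and $0$ on $[1,\infty]$, and put
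$$
S_b=\sum_{i\le b<j}(y_j-y_i)^{-3},\qquad \chi_b=\psi(L^{-3}S_b).
$$
Clearly $S_b\ge d_b^{-3}$, so $\chi_b=0$ if $d_b\le 1/L$. For good $H$, grouping the $y_j$ into unit intervals gives
$$
S_b=O\bigl(L(1+d_b^{-3})\bigr). \tag{7}
$$
For $I=\{a,\dots,b\}$ with $k-m<a\le k<b\le k+m$, let
$$
\chi_I=\chi_{a-1}\chi_b\prod_{a\le i<b,\ i\ne k}(1-\chi_i),\qquad R=1-\sum_I\chi_I .
$$
The sum telescopes:
$$
1-R=\Bigl(1-\prod_{i=1}^m(1-\chi_{k-i})\Bigr)\Bigl(1-\prod_{i=1}^m(1-\chi_{k+i})\Bigr).
$$
So $0\le R\le1$. By (7), a good $H$ with $R\neq0$ has $m$ consecutive gaps of size $O(L^{-2/3})$ next to the $k$th. For $G$ this is rare:
$$
\mathbb P\bigl(m+1\text{ of the }y_j\text{ lie in a subinterval of }[-L,L]\text{ of length }L^{-1/2}\bigr)=O(n^{-2}). \tag{8}
$$
To see this, cover $[-L,L]$ by $O(L^{3/2})$ overlapping intervals of length $2L^{-1/2}$. For the GUE, the $y_j$ have a bounded one-point density. By Hadamard's inequality, a given interval therefore contains at least $m/2$ points with probability $O(L^{-m/4})$. The GOE reduces to this case, because every second point of the superposition of two independent GOE spectra of orders $n$ and $n+1$, with a common weight, forms a GUE spectrum [8].

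Let $\mathcal S_I$ be the self-adjoint matrices indexed by $I$, with the Hilbert–Schmidt norm. Label the eigenvalues of $A\in\mathcal S_I$ increasingly by $I$, and let $g(A)$ be $\rho(\gamma_k)$ times the difference of those labelled $k+1$ and $k$. This function is $1$-Lipschitz.

Choose radial Schwartz functions $w,\varphi$ on $\mathcal S_I$ as follows. The function $w$ is a probability density with $\hat w$ supported in the unit ball. The transform $\hat\varphi$ equals $1$ on the unit ball and vanishes outside the ball of radius $2$. Define their dilates by $\hat w_\xi=\hat w(\cdot/\xi)$ and $\hat\varphi_\xi=\hat\varphi(\cdot/\xi)$. Put
$$
\xi_0=L^{102},\qquad \xi_1=n^{3/2}L^{-72},\qquad \eta=L/\xi_1\preceq n^{-3/2},
$$
$$
f_I=\mathbf 1_{\{g\le s\}}*w_{\xi_1},\qquad A_I=\operatorname{diag}(y_i)_{i\in I},\qquad \Phi_s=\sum_I\chi_I\cdot(f_I*\varphi_{\xi_0})(A_I).
$$
Both convolutions are invariant under conjugation and under adding multiples of the identity.

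The goal of this section is to show that, for every generalized Wigner matrix and up to negligible errors,
$$
F_n^H(s-\eta)-\mathbb E R(H)\le\mathbb E\Phi_s(H)\le F_n^H(s+\eta). \tag{9}
$$
Thus $\Phi_s$, which varies only on the scale $L^{-102}$, determines the gap distribution down to the scale $\eta$.

### 2.2. Derivative bounds

Fix a good $H$ and put $Y=n(H-\gamma_k)$. For complex matrices $V$, let
$$
|V|=n\max_{i,j}|u_i^*Vu_j|,\qquad \mathcal B=\{V:|V|\le L^{-5}\}.
$$
Note that $|E_\alpha|\le2L$. If $z$ has distance at least $L^{-3}$ from all $y_j$, then $\sum_j|z-y_j|^{-1}=O(L^4)$. So the Neumann series converges on $\mathcal B$ and gives
$$
\bigl|u_i^*\bigl((z-Y-nV)^{-1}-(z-Y)^{-1}\bigr)u_j\bigr|\le\frac{2|V|}{|z-y_i|\,|z-y_j|}. \tag{10}
$$
The spectrum of $Y+nV$ thus stays in the discs of radius $L^{-3}$ about the $y_j$. A component of their union contains at most $\sqrt L$ centers. By continuity, each eigenvalue moves by at most $L^{-2}$.

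If $d_b<1/(2L)$, it follows that $\chi_b(H+V)=0$ for all $V\in\mathcal B\cap\mathcal S_n$. Otherwise consider, for a fixed polynomial $q$,
$$
S_b^q=\sum_{i\le b<j}(y_j-y_i)^{-3}\,\frac{q(\lambda_j)-q(\lambda_i)}{\lambda_j-\lambda_i}.
$$
It is symmetric in each of two separated groups of eigenvalues. Hence $S_b^q(H+V)$ is holomorphic on $\mathcal B$, and it is $O(L^4)$ there by (7). The choice $q(x)=x$ gives $S_b$.

Suppose that both gaps bounding $I$ are at least $1/(2L)$. Let $U$ have the columns $u_i$, $i\in I$, and let $\Gamma$ bound the union of the discs of radius $1/(4L)$ about these $y_i$. We use the effective Hamiltonian of des Cloizeaux [4],
$$
A(V)=K_0^{-1/2}K_1K_0^{-1/2},\qquad K_j=\frac1{2\pi i}\oint_\Gamma z^j\,U^*(z-Y-nV)^{-1}U\,dz .
$$
By (10), $K_0=1+O(L^{-4})$, and $A$ is holomorphic and $O(L)$ on $\mathcal B$. For $V\in\mathcal S_n$, let $P_V$ be the spectral projection of the cluster. The columns of $P_VUK_0^{-1/2}$ are an orthonormal basis of its range, so $A(V)\in\mathcal S_I$ is conjugate to $A_I(H+V)$. By Cauchy's estimates, the derivatives of $A$ and $\chi_I$ of order $j\ge1$ are $O(L^{6j})$ on $\frac12\mathcal B\cap\mathcal S_n$, in the norm $|\cdot|$.

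Call a smooth, conjugation invariant function on $\mathcal S_n$ *regular* if its partial derivatives of order $j\ge0$ in the $x_\alpha$ are

- $O(L^{C_0(j+1)})$ on $H+\frac12\mathcal B$ for every good $H$, where $C_0$ is a large absolute constant;
- bounded everywhere by a polynomial in $n+\|H\|$.

Changing boundedly many coordinates by $O(L/\sqrt n)$ is a perturbation in $\frac12\mathcal B$. Up to negligible errors, the first bound may therefore be used in expected Taylor remainders with respect to boundedly many coordinates.

Put $T_q\Phi(H)=\frac d{dt}\Phi(H+tq(H))|_{t=0}$. For $f=f_I*\varphi_{\xi_0}$ we have
$$
T_qS_b=-3S_b^q,\qquad T_q\,f(A_I)=df(A_I)\bigl[\,n\bigl(q(\gamma_k+A_I/n)-q(\gamma_k)\bigr)\bigr]. \tag{11}
$$
The derivatives of $f$ of order $j$ are $O(\xi_0^j)$. Consequently, *for $\Phi=\Phi_s$ and $\Phi=R$, the functions $\Phi$, $T_q\Phi$ and $T_x^2\Phi$ are regular.* The global bound follows from the same argument, with discs of radius $n^{-2}$ and the ball $|V|\le n^{-4}$. All of this also applies to $H\mapsto\Phi(rH)$ with $r=1+O(n^{-1})$, since that only rescales $\psi$ and $f$.

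### 2.3. Removing the high frequencies

Up to negligible errors, $\mathbf 1_{\{g\le s-\eta\}}\le f_I\le\mathbf 1_{\{g\le s+\eta\}}$. So (9) holds with $f_I$ in place of $f_I*\varphi_{\xi_0}$. Moreover $f_I*\varphi_\xi=f_I$ for $\xi\ge\xi_1$. By dyadic summation, it remains to show that
$$
\mathbb E\bigl[\chi_I\cdot\bigl(f_I*(\varphi_{2\xi}-\varphi_\xi)\bigr)(A_I)\bigr]\ \text{ is negligible, uniformly for }\xi_0\le\xi\le\xi_1. \tag{12}
$$

*Resampling.* Put $\sigma=L\xi^{-1/3}$, so that
$$
\xi\sigma^3=L^3,\qquad L^{25}n^{-1/2}\le\sigma\le L^{-33}.
$$
Independently give each $\alpha$ one of the labels $1,2,3$, each with probability $\sigma^2/n$, and otherwise no label. Replace every labelled $x_\alpha$ by an independent copy $x_\alpha'$. The resulting matrix $H+V$ has the law of $H$, so we may evaluate (12) at $H+V$.

From now on we condition on a good $H$. The coordinates of $V$ are then independent. Since $\sum_\alpha|u_i^*E_\alpha u_j|^2\le1$, the variable $nu_i^*Vu_j$ has variance $O(L^2\sigma^2)$. Its mean is $-3\sigma^2u_i^*Hu_j$. By Rosenthal's inequality all its $L^r$ norms are $O(L\sigma)$. Hence the event $\mathcal E=\{|V|\le L^2\sigma\}$ holds w.o.p.

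We may assume that the gaps of $H$ bounding $I$ are at least $1/(2L)$, since otherwise $\chi_I(H+V)=0$ on $\mathcal E$. Write the convolution as $\int f_I(X)(\varphi_{2\xi}-\varphi_\xi)(A(V)-X)\,dX$. The part $\|X\|>n$ is negligible. On the rest, Fourier inversion costs a fixed power of $n$. It therefore suffices to show that
$$
\mathbb E\bigl[\mathbf 1_{\mathcal E}\,\chi_I(H+V)\,e^{i\Theta(V)}\bigr],\qquad \Theta(V)=\operatorname{tr}\Xi A(V),
$$
is negligible, uniformly for $\Xi\in\mathcal S_I$ with $\xi\le\|\Xi\|\le4\xi$.

*Reduction to a cubic phase.* The homogeneous part of $\Theta$ of degree $j$ is $O(\xi L(L^5|V|)^j)$. On $\mathcal E$, the parts of degree at least four add up to $O(L^{32}\sigma)=O(L^{-1})$. Let $\Theta_{\le3}$ be the cubic Taylor polynomial. Expanding $\chi_I$ and $e^{i(\Theta-\Theta_{\le3})}$ to a high fixed order replaces the integrand by $\Pi(V)e^{i\Theta_{\le3}(V)}$, with an error $O(n^{-K})$ for any prescribed $K$. Here $\Pi$ is a polynomial of bounded degree whose coefficients are bounded by a power of $n$.

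We can now drop $\mathbf 1_{\mathcal E}$ and treat the monomials of $\Pi$ separately. Each involves a bounded set $Z$ of coordinates. So it suffices to show that $\mathbb Ee^{i\Theta_{\le3}(V)}$ is negligible when the coordinates in $Z$ are frozen at arbitrary values.

*Differencing.* We use Weyl differencing, in the manner of Götze [9]. Let $B$ be the third derivative of $\Theta$ at $0$. It is a trilinear form of norm $O(\xi L^{16})$. Given the labels, the unfrozen part of $V$ is a sum of three independent matrices, one for each label. Apply the Cauchy–Schwarz inequality once for each of them, and then Jensen's inequality for the labels. All terms of lower degree cancel, and
$$
\bigl|\mathbb Ee^{i\Theta_{\le3}(V)}\bigr|^8\le\mathbb Ee^{iB(W_1,W_2,W_3)}. \tag{13}
$$
Here $W_j=\sum(x_\alpha'-x_\alpha'')E_\alpha$, summed over the $\alpha\notin Z$ with label $j$, and the $x''_\alpha$ are further independent copies. As before, $|W_j|\le L^2\sigma$ w.o.p.

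*Passing to Gaussian matrices.* Condition on $W_2$, $W_3$ and the positions of the labels $2$ and $3$. Let $Z'$ be the union of $Z$ and these positions. W.o.p., $Z'$ has at most $n$ elements and
$$
b_\alpha:=B(E_\alpha,W_2,W_3)=O(L^{24}/\sigma)=o(\sqrt n).
$$
In this range $\mathbb E\cos\bigl(b_\alpha(x_\alpha'-x_\alpha'')\bigr)\le1-c_1b_\alpha^2/n$ for some $c_1>0$. The $\alpha\notin Z'$ carry the label $1$ independently, with probability at least $\sigma^2/n$. The expectation over $W_1$ is therefore at most
$$
\exp\Bigl(-\frac{c_1\sigma^2}{n^2}\sum_{\alpha\notin Z'}b_\alpha^2\Bigr)\le2\exp\Bigl(-\frac{c_1\sigma^2}{n^2}\sum_{\alpha}b_\alpha^2\Bigr)=2\,\mathbb E_{G_1}e^{iB(G_1,W_2,W_3)}.
$$
We used that $Z'$ contributes only $O(L^{48}/n)$ to the exponent. The matrix $G_1$ has independent $N(0,2c_1\sigma^2/n^2)$ coordinates.

The last expression is positive for all $W_2,W_3$, and $|G_1|\le L^2\sigma$ w.o.p. So we may repeat the step for $W_2$ and then for $W_3$. This bounds (13), up to a negligible error, by $8\,\mathbb Ee^{iB(G_1,G_2,G_3)}$ with independent copies $G_j$ of $G_1$. This expectation can only grow if a $G_j$ is replaced by its orthogonal projection onto a subspace, as one sees by integrating over that $G_j$ first.

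*Choice of the subspaces.* Pick $i,l\in I$ with $|\Xi_{li}|\ge\xi/(2m)$, and a unimodular $\zeta$ with $\zeta\Xi_{li}>0$. Fix $J$, and split the $2J$ indices following $I$ into pairs $(j,j')$. Project $G_1,G_2,G_3$ onto the real spans, over all pairs, of
$$
u_iu_j^*+u_ju_i^*,\qquad u_ju_{j'}^*+u_{j'}u_j^*,\qquad \zeta u_{j'}u_l^*+\bar\zeta u_lu_{j'}^*,
$$
respectively.

The Neumann series for $K_0$ and $K_1$ are sums over walks from $I$ to $I$. The only nontrivial walks that use each of the three subspaces at most once are $i\to j\to j'\to l$ and their reversals. So the trilinear part of $A$ is that of $K_1-\frac12(K_0A_I+A_IK_0)$, with $A_I=A_I(H)$. In it, such a walk has the weight
$$
\frac1{2\pi i}\oint_\Gamma\frac{\bigl(z-\frac12(y_i+y_l)\bigr)\,dz}{(z-y_i)(z-y_j)(z-y_{j'})(z-y_l)}
=\frac{1/2}{(y_j-y_i)(y_{j'}-y_i)}+\frac{1/2}{(y_j-y_l)(y_{j'}-y_l)}\ge\frac1{4L^2}.
$$
The projected form is thus a sum of $J$ independent terms $t\,g_1g_2g_3$. The $g_\nu$ are independent standard normals, and each $t$ is at least a constant times $\xi\sigma^3L^{-2}=L$. Since
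$$
\mathbb Ee^{itg_1g_2g_3}=\mathbb E(1+t^2g_1^2)^{-1/2}=O(t^{-1/2}),
$$
the expression (13) is $O(L^{-J/2})$. As $J$ was arbitrary, this proves (12), and hence (9).

## 3. A proof of the conjectured rate

We use the following relaxation estimate of Bourgade ([2], Corollary 3.3; see also [17], Section 2). Let $H_0$ be a generalized Wigner matrix whose variances have row sums $1$, independent of $G$, and let $n^{-1/2}\le t<1$. Then the spectrum of $e^{-t/2}H_0+(1-e^{-t})^{1/2}G$ can be coupled with a GOE or GUE spectrum $(\mu_j)$ so that, w.o.p. and for all bulk indices $j$,
$$
|(\lambda_{j+1}-\lambda_j)-(\mu_{j+1}-\mu_j)|\le L/(n^2t). \tag{14}
$$

We add a Gaussian component to $H$, while thinning and rescaling the entries so that the third moments do not move. For $0\le t\le1/2$, let $H(t)$ have the coordinates
$$
x_\alpha(t)=(1-t)^{-1}\epsilon_\alpha x_\alpha+\sqrt t\,g_\alpha .
$$
Here $\epsilon_\alpha\in\{0,1\}$ has mean $(1-t)^3$, the variable $g_\alpha$ is centered normal with the variance of $x_\alpha$, and all variables are independent. The first three moments of $x_\alpha(t)$ do not depend on $t$, and $H(t)$ is a generalized Wigner matrix uniformly in $t$.

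Let $\Phi$ be regular and $\Lambda(t)=\mathbb E\Phi(H(t))$. We claim that, for every fixed $J\ge1$,
$$
\Lambda^{(J)}(t)=O(L^{5C_0J}). \tag{15}
$$
The law of one coordinate acts on a test function $\phi$ by
$$
\ell_t[\phi]=(1-t)^3\,\mathbb E\phi\Bigl(\frac{x_\alpha}{1-t}+\sqrt t\,g_\alpha\Bigr)+\bigl(1-(1-t)^3\bigr)\,\mathbb E\phi(\sqrt t\,g_\alpha).
$$
By Gaussian integration by parts, $\partial_t^j\ell_t[\phi]$ is a finite sum of terms $\mathbb E[a_r\phi^{(r)}(X)]$ with $r\le2j$. Here $X$ is one of the two arguments displayed, and all moments of $\sqrt nX$ and $n^{r/2}a_r$ are bounded.

For $j\ge1$ this functional vanishes on cubic polynomials. So $\phi$ may be replaced by its fourth-order Taylor remainder at $0$. Every term then carries a factor $n^{-2}$ and a derivative of $\phi$ of order at most $\max(4,2j)\le4j$.

Now apply the Leibniz rule to the product law. There are $O(n^{2d})$ terms in which exactly $d$ factors are differentiated. Taking the Taylor remainder in each of these $d$ coordinates bounds such a term by $O(n^{-2d}L^{C_0(4J+1)})$. This proves (15).

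Take $t_0=L^{-5C_0-1}$ and $J=\lceil1/\delta\rceil$. By (15), the $J$th difference of $\Lambda$ with step $t_0$ is $O(L^{-J})=O(n^{-1})$. This gives the Richardson extrapolation formula
$$
\mathbb E\Phi(H)=\sum_{j=1}^J(-1)^{j-1}\binom Jj\,\mathbb E\Phi\bigl(H(jt_0)\bigr)+O(n^{-1}), \tag{16}
$$
whose weights add up to $1$.

All variances are of order $1/n$, so we can split off a multiple of $G$ from $H(jt_0)$. Up to a scalar factor $1+O(n^{-1})$, this puts $H(jt_0)$ into the form required for (14), with a time comparable to $t_0$. Its gaps $d_i$, $|i-k|\le m$, thus agree w.o.p. with Gaussian ones up to an error $\preceq n^{-1}$. From (6), (8) and (9) we get
$$
\mathbb ER\bigl(H(jt_0)\bigr)=O(n^{-2}),\qquad \mathbb E\Phi_s\bigl(H(jt_0)\bigr)-F_n^G(s)\preceq n^{-1}.
$$
By (16), both $\mathbb ER(H)$ and $\mathbb E\Phi_s(H)-F_n^G(s)$ are then $\preceq n^{-1}$. Applying (9) to $H$ at $s\pm\eta$, and using (6) once more, proves (2).

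*Remark.* Moment matching [15], as extended in [17], compares $H$ with a single Gaussian divisible matrix. No such matrix shares four moments with a two-point law. Formula (16) avoids this obstruction by comparing $H$ with a signed combination of them.

## 4. A proof of the expansion

Assume (3), and let $H_u=H\sin u+G\cos u$ for $0\le u\le\pi/2$, with $G$ independent of $H$. Let $\Phi$ be $\Phi_s$ or $R$, possibly composed with a scalar factor $1+O(n^{-1})$.

Write $D=\sum_\alpha E_\alpha\partial_\alpha$ for the matrix gradient, so that $T_q\Phi=\operatorname{tr}(q(H)D\Phi)$. For a polynomial $P$ in the $D_{ab}$, put $\langle P\rangle=\mathbb E(P\Phi)(H_u)$. All polynomials below have bounded degree, boundedly many terms and bounded coefficients. Let
$$
M=n^{-1}+\max|\langle P\rangle|,
$$
where the maximum is over the *nonconstant* monomials up to some degree. This degree grows from step to step, but it remains an absolute constant. By regularity, $M\preceq1$.

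We use the cumulant expansion ([11], Proposition 3.1),
$$
\mathbb E[x\,\Psi(x)]=\sum_{j\ge1}\frac{\kappa_{j+1}(x)}{j!}\,\mathbb E\Psi^{(j)}(x).
$$
By regularity, it can be truncated at a fixed order so that all remainders below add up to $\preceq n^{-2}$. Applied repeatedly, it removes the entries of $H_u$ from an expectation by the following rules.

- An off-diagonal entry $h_{ab}$ that occurs once becomes $n^{-1}\theta D_{ab}+n^{-3/2}P'$.
- An off-diagonal factor $h_{ab}h_{ba}$ becomes $n^{-1}+n^{-3/2}P'$.
- In any case, an entry that occurs $j\ge1$ times, counting its conjugate, becomes $n^{-\max(1,j/2)}P'$.

Here $P'$ stands for a polynomial in the derivatives with respect to that entry.

### 4.1. Rotations

For a partition $\pi$, let $\operatorname{tr}_\pi H=\prod_i\operatorname{tr}H^{\pi_i}$. Call $P$ *null* if it is homogeneous of degree $d\ge1$ and annihilates $\operatorname{tr}_\pi$ for all partitions $\pi$ of $d$. A monomial in which some index occurs an odd number of times is null, as conjugation by a diagonal sign matrix shows. We claim that
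$$
\langle P\rangle\preceq n^{-1}M\qquad\text{for null }P. \tag{17}
$$

Let $\mathcal J$ be the set of indices in $P$. An anti-self-adjoint matrix $X$ supported on $\mathcal J\times\mathcal J$ acts on polynomials with indices in $\mathcal J$ by
$$
X\cdot Q=\frac d{dt}Q(e^{tX}De^{-tX})\Big|_{t=0}.
$$
The operators of degree $d$ are dual to the forms of degree $d$ on $\mathcal S_{\mathcal J}$. In this duality, the span of all $X\cdot Q$ is the annihilator of the invariant forms, and these are spanned by the $\operatorname{tr}_\pi$. So it suffices to treat $P=X\cdot Q$.

Differentiating the conjugation invariance of $\Phi$ gives
$$
(X\cdot Q)\Phi=\sum_{a,b\in\mathcal J}X_{ab}\sum_{c=1}^n\bigl(h_{bc}D_{ca}-h_{ca}D_{bc}\bigr)Q\Phi .
$$
Take expectations. The terms with $c\in\mathcal J$ are $\preceq n^{-1}M$. For $c\notin\mathcal J$ the second cumulant terms cancel, and the cumulants of order at least four contribute $\preceq n^{-1}M$ in total.

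The third cumulants leave $O(n)$ terms $n^{-3/2}\langle P'\rangle$. This proves (17) with $n^{-1/2}$ in place of $n^{-1}$. But the index $c$ occurs exactly three times in each monomial of these $P'$, so they are null too. Applying the weaker bound to them gives (17).

Let $C_l=D_{a_1a_2}D_{a_2a_3}\cdots D_{a_la_1}$ be a cycle on $l$ distinct indices, and let $C_\pi$ be a product of disjoint cycles of lengths $\pi_i$. For partitions of the same number, $C_\pi\operatorname{tr}_{\pi'}$ is nonzero exactly when $\pi=\pi'$. Every homogeneous $P$ therefore equals
$$
\sum_\pi\frac{P\operatorname{tr}_\pi}{C_\pi\operatorname{tr}_\pi}\,C_\pi
$$
modulo null polynomials. In particular, the position of the cycles does not matter.

We have $C_2\operatorname{tr}H^2=2/\theta$ and $C_4\operatorname{tr}H^4=4/\theta^3$. An off-diagonal $E_\alpha$ has the nonzero eigenvalues $\pm1/\sqrt2$. Modulo null polynomials, this gives
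$$
\partial_\alpha^2\equiv\theta C_2+C_{(1,1)}\quad(\alpha\text{ diagonal}),\qquad
\partial_\alpha^4\equiv3\theta^3C_4+3\theta^2C_{(2,2)}\quad(\alpha\text{ off-diagonal}). \tag{18}
$$

### 4.2. Cycles as deformations of the spectrum

Let $U_0=1$, $U_1=x$ and $U_{l+1}=xU_l-U_{l-1}$ be the Chebyshev polynomials. For a monomial $Q$, possibly constant, and a cycle disjoint from it, we claim that
$$
\theta^l\langle QC_{l+1}\rangle-n^{-1}\,\mathbb E\,QT_{U_l}\Phi\preceq n^{-1/2}M. \tag{19}
$$
To prove it, expand
$$
n^{-1}\,\mathbb E\,QT_{x^j}\Phi=n^{-1}\sum_{a_0,\dots,a_j}\mathbb E\,Q\bigl(h_{a_0a_1}\cdots h_{a_{j-1}a_j}D_{a_ja_0}\Phi\bigr)
$$
by the rules above. Every resulting term contains a derivative of $\Phi$.

Suppose that a walk $a_0,\dots,a_j$ meets the indices of $Q$ and has $v$ other vertices. It then has at least $v$ distinct edges on which $Q$ does not act. These walks contribute $\preceq n^{-1}M$.

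For the other walks, $Q$ commutes with the entries. A walk with $v$ vertices has at least $v-1$ distinct edges, and each yields a factor $n^{-1}$ or smaller. Up to an error $\preceq n^{-1/2}M$, we are left with the leading terms of the walks on trees that use each edge at most twice.

Up to relabelling, such a walk is determined by its successive distances from $a_0$. These form a path in $\{0,1,2,\dots\}$ with $j$ steps $\pm1$, from $0$ to some $l$. Let $b_{jl}$ be the number of such paths. The $l$ edges used once form a cycle together with $D_{a_ja_0}$. By (17), the sum is therefore $\sum_lb_{jl}\theta^l\langle QC_{l+1}\rangle$, within the stated error. The recurrence gives $x^j=\sum_lb_{jl}U_l$ with $b_{jj}=1$, and (19) follows.

Since $T_{U_l}\Phi$ is regular, (17) and (19) show that $\langle P\rangle\preceq n^{-1}+n^{-1/2}M$ for every nonconstant monomial. Using this twice gives
$$
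M\preceq n^{-1}.
$$
So null polynomials have $\langle P\rangle\preceq n^{-2}$, and the error in (19) is $\preceq n^{-3/2}$.

Because $T_{U_0}\Phi=0$, we get $\langle C_{(1,1)}\rangle\preceq n^{-3/2}$. Formula (19) for the regular function $T_x\Phi$, with $Q=1$, gives $\mathbb E\,C_2T_x\Phi\preceq n^{-1/2}$. Hence also $\langle C_{(2,2)}\rangle\preceq n^{-3/2}$. Up to errors $\preceq n^{-3/2}$, (18) now yields
$$
\langle\partial_\alpha^2\rangle=n^{-1}\mathbb ET_x\Phi\quad(\alpha\text{ diagonal}),\qquad
\langle\partial_\alpha^4\rangle=3n^{-1}\mathbb ET_{x^3-2x}\Phi\quad(\alpha\text{ off-diagonal}). \tag{20}
$$

### 4.3. The modified scaling

The cumulant expansion gives
$$
\frac d{du}\mathbb E\Phi(H_u)=\frac{\tau(\sin^2u)'}{2n}\sum_{\alpha\text{ diagonal}}\langle\partial_\alpha^2\rangle+\sum_{j\ge3}\frac{(\sin^ju)'}{j!}\sum_\alpha\kappa_j(x_\alpha)\langle\partial_\alpha^j\rangle .
$$
For off-diagonal $\alpha$, the operator $\partial_\alpha^3$ is null, so these terms add up to $\preceq n^2\cdot n^{-3/2}\cdot n^{-2}=n^{-3/2}$. Since $M\preceq n^{-1}$, the diagonal terms with $j\ge3$ and all terms with $j\ge5$ obey the same bound. The off-diagonal $\kappa_4(x_\alpha)$ add up to $2\kappa+O(n^{-1})$.

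Up to an error $\preceq n^{-3/2}$, we thus obtain from (20)
$$
\frac d{du}\mathbb E\Phi(H_u)=n^{-1}\,\mathbb E\,T_{\partial_up_u}\Phi,\qquad p_u(x)=\frac{\kappa\sin^4u}{4}(x^3-2x)+\frac{\tau\sin^2u}2\,x. \tag{21}
$$
Note that $p_0=0$ and $p_{\pi/2}=p$.

Near $\gamma_k$, the deformation in (21) is a translation, which leaves the gaps unchanged, plus a dilation. We cancel the dilation with the scale factor
$$
r(u)=\exp\bigl((c_k-p_u'(\gamma_k))/n\bigr).
$$
Now let $\Phi$ be $\Phi_s$ or $R$, and apply (21) to $\Phi^u=\Phi(r(u)\,\cdot)$. Up to an error $\preceq n^{-3/2}$,
$$
\frac d{du}\mathbb E\Phi\bigl(r(u)H_u\bigr)=n^{-1}\,\mathbb E\,T_q\Phi^u,\qquad q(x)=\partial_u\bigl(p_u(x)-p_u'(\gamma_k)x\bigr).
$$

Here $q'(\gamma_k)=0$. For a good matrix, the direction in the second formula of (11) is therefore $O(L^2/n)$. The divided differences in $S_b^q$ are $O((L+y_j-y_i)/n)$, so $S_b^q\preceq n^{-1}$ when $d_b\ge1/(2L)$. Hence $\mathbb ET_q\Phi^u\preceq n^{-1}$. Integrating over $u$ gives
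$$
\mathbb E\Phi(H)-\mathbb E\Phi(e^{c_k/n}G)\preceq n^{-3/2}.
$$

For $\Phi=R$, this and (8) give $\mathbb ER(H)\preceq n^{-3/2}$. For $\Phi=\Phi_s$, apply (9) to $H$ and to $e^{c_k/n}G$, and use (6). The result is
$$
F_n^H(s)-F_n^G(e^{-c_k/n}s)\preceq n^{-3/2}.
$$
By (6), $s(F_n^G)'(s)$ is bounded, so we may replace $e^{c_k/n}$ by $1+c_k/n$. This proves (4). The mean value theorem and (6) then give
$$
F_n^G(e^{-c_k/n}s)=F_n^G(s)-\frac{c_k}n\,sF_\infty'(s)+o(n^{-1}),
$$
which is (5).

*Remark.* The factor $r(u)$ plays the part of the extra scaling parameter in [1]. Infinitesimal rotations are familiar from Stein's method; see Meckes [12]. Iterated cumulant expansions that gain from unmatched indices were used at the spectral edge by Schnelli and Xu [13].

## 5. Relation to the Tao–Vu shift

Tao and Vu [16] predicted that the fourth moment enters $\mathbb E\lambda_k$ through the term $\kappa(\gamma_k^3-2\gamma_k)/(4n)$. Landon and Sosoe [10] confirmed this with an error $o(n^{-1})$. That precision says nothing about the $n^{-2}$ change of a single gap, but the two results can be compared in the other direction.

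Integrate (4) over $0\le s\le n^\varepsilon$, and use rigidity for larger $s$. With $\mu_j$ the eigenvalues of $G$, and after renaming $\varepsilon$,
$$
\mathbb E(\lambda_{k+1}-\lambda_k)=\Bigl(1+\frac{p'(\gamma_k)}n\Bigr)\mathbb E(\mu_{k+1}-\mu_k)+O(n^{-5/2+\varepsilon}).
$$
Sum this over $j\le k<l$ in the bulk. Since $\mathbb E\mu_k=\gamma_k+O(n^{-1+\varepsilon})$, summation by parts gives
$$
\mathbb E(\lambda_l-\mu_l)-\mathbb E(\lambda_j-\mu_j)=\frac{p(\gamma_l)-p(\gamma_j)}n+O(n^{-3/2+\varepsilon}).
$$
This recovers the increments of the Tao–Vu shift with a smaller error. The scale adjustment $c_k/n$ in (4) is the slope of the shift at $\gamma_k$.

## References

[1] Bornemann, F. (2016). A note on the expansion of the smallest eigenvalue distribution of the LUE at the hard edge. *Ann. Appl. Probab.* **26** 1942–1946.

[2] Bourgade, P. (2022). Extreme gaps between eigenvalues of Wigner matrices. *J. Eur. Math. Soc.* **24** 2823–2873.

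[3] Cule, M. and Samworth, R. (2010). Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density. *Electron. J. Stat.* **4** 254–270.

[4] des Cloizeaux, J. (1960). Extension d'une formule de Lagrange à des problèmes de valeurs propres. *Nuclear Phys.* **20** 321–346.

[5] Edelman, A., Guionnet, A. and Péché, S. (2016). Beyond universality in random matrix theory. *Ann. Appl. Probab.* **26** 1659–1697.

[6] Erdős, L. and Yau, H.-T. (2015). Gap universality of generalized Wigner and β-ensembles. *J. Eur. Math. Soc.* **17** 1927–2036.

[7] Erdős, L., Yau, H.-T. and Yin, J. (2012). Rigidity of eigenvalues of generalized Wigner matrices. *Adv. Math.* **229** 1435–1515.

[8] Forrester, P. J. and Rains, E. M. (2001). Interrelationships between orthogonal, unitary and symplectic matrix ensembles. In *Random Matrix Models and Their Applications. MSRI Publ.* **40** 171–207.

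[9] Götze, F. (1979). Asymptotic expansions for bivariate von Mises functionals. *Z. Wahrsch. Verw. Gebiete* **50** 333–355.

[10] Landon, B. and Sosoe, P. (2020). Applications of mesoscopic CLTs in random matrix theory. *Ann. Appl. Probab.* **30** 2769–2795.

[11] Lytova, A. and Pastur, L. (2009). Central limit theorem for linear eigenvalue statistics of random matrices with independent entries. *Ann. Probab.* **37** 1778–1840.

[12] Meckes, E. (2008). Linear functions on the classical matrix groups. *Trans. Amer. Math. Soc.* **360** 5355–5366.

[13] Schnelli, K. and Xu, Y. (2022). Convergence rate to the Tracy–Widom laws for the largest eigenvalue of Wigner matrices. *Comm. Math. Phys.* **393** 839–907.

[14] Tao, T. (2013). The asymptotic distribution of a single eigenvalue gap of a Wigner matrix. *Probab. Theory Related Fields* **157** 81–106.

[15] Tao, T. and Vu, V. (2011). Random matrices: Universality of local eigenvalue statistics. *Acta Math.* **206** 127–204.

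[16] Tao, T. and Vu, V. (2011). Random matrices: Localization of the eigenvalues and the necessity of four moments. *Acta Math. Vietnam.* **36** 431–449.

[17] Zhang, A. (2025). Quantitative gap universality for Wigner matrices. Preprint, arXiv:2507.20442.
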